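# Complete asymptotic expansions for periodic homogenization in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study elliptic systems with smooth periodic coefficients $A(x/\varepsilon)$ and Dirichlet data $g(x,x/\varepsilon)$. In a smooth uniformly convex domain of any dimension, we prove that the solution has an interior asymptotic expansion to all orders. It runs in powers of $\varepsilon^{1/2}$ and $\log\varepsilon$, and its coefficients are almost periodic in $1/\varepsilon$. We compute the first almost periodic term. We also prove that the homogenized boundary datum is Lipschitz but in general not $C^1$, and we find the sharp $L^2$ rates: $\varepsilon^{1/2}$ for $d\ge3$ and $(\varepsilon|\log\varepsilon|)^{1/2}$ for $d=2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a smooth bounded domain with boundary $\Gamma$ and outer normal $n(x)$. Let $A$ be a smooth, real, $\mathbb Z^d$-periodic tensor with $A\xi\cdot\xi\ge c|\xi|^2$ for all matrices $\xi$. Systems are allowed and no symmetry is assumed. For $F\in C^\infty(\overline\Omega)$ and $g\in C^\infty(\Gamma\times\mathbb T^d)$ consider
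$$L_\varepsilon u_\varepsilon:=-\nabla\cdot A(x/\varepsilon)\nabla u_\varepsilon=F\ \text{ in }\Omega,\qquad u_\varepsilon=g(x,x/\varepsilon)\ \text{ on }\Gamma. \tag{1.1}$$
The two-scale expansion of [BLP] solves the equation to all orders but violates the boundary condition, even when $g=0$. The boundary layer problem is to find the true expansion.

**Notation.** Put $m=d-1$, $L=L_1$, $\Lambda=2\pi\mathbb Z^d$ and $e_k(\theta)=e^{ik\cdot\theta}$. Let $\bar L=-\nabla\cdot\bar A\nabla$ be the homogenized operator, and $\bar P$ its Poisson operator in $\Omega$, with kernel $\bar P(x,y)$. The correctors satisfy $L(y_j-\chi^j)=0$, and $\chi_n=n_j\chi^j$. Let $\mathcal R$ be the set of rational unit vectors. The *height* $H(p)$ of $p\in\mathcal R$ is the length of the shortest nonzero vector of $\Lambda\cap\mathbb Rp$.

For $g\in C^\infty(\mathbb T^d)$, the bounded solution of $LV=0$ in $\{y\cdot n<s\}$ with data $g$ has a limit as $y\cdot n\to-\infty$ [MV, AA, GM1, P]. This *tail* has the form
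$$\sum_{k\in\Lambda\cap\mathbb Rn}\mathsf t_k(n;g)\,e^{i(k\cdot n)s}.$$
It can depend on the phase $s$ only if $n\in\mathcal R$. Let $\bar u$ solve $\bar L\bar u=F$ with boundary values $\bar g(x)=\mathsf t_0(n(x);g(x,\cdot))$.

### Previous results

For uniformly convex $\Omega$, Gérard-Varet and Masmoudi [GM2] proved that $u_\varepsilon\to\bar u$. The best known rates are due to Armstrong, Kuusi, Mourrat and Prange [AKMP] for $d\ge4$, and to Shen and Zhuge [SZ1] for $d=2,3$. For $2\le q<\infty$ and every $\sigma>0$,
$$\|u_\varepsilon-\bar u\|_{L^q}^q\le C\varepsilon^{1-\sigma}\quad(d\ge3),\qquad \|u_\varepsilon-\bar u\|_{L^q}^q\le C\varepsilon^{1/2-\sigma}\quad(d=2).$$
The planar exponent matches the constant-coefficient bound of [ASS] and has been regarded as optimal. The authors of [AKMP] did not expect the loss $\sigma$ to be removable for merely smooth data.

Shen and Zhuge [SZ2] proved that $\bar g\in W^{1,q}$ for all $q<\infty$. Zhuge treated domains of finite type [Z1]. He also expanded eigenvalues to first order, with error $O(\varepsilon^{3/2-\sigma})$ for $d\ge3$ and $O(\varepsilon^{5/4-\sigma})$ for $d=2$ [Z2]. Moskow [Mo] recently found a cell equation for computing $\mathsf d(n):=\mathsf t_0(n;\chi_n)$, and observed numerically that $\mathsf d$ has kinks at rational normals.

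Higher-order corrections have been studied for polygons [AA, GM1]. For oscillating coefficients and a curved boundary, to my knowledge no term of the boundary layer beyond its limit was known.

### Results

When $\Omega$ is uniformly convex, let $x_p$ be the boundary point with normal $p$, and let $\gamma$ be the Gauss curvature. Let $\mathcal N\subset\mathbb R$ be the additive group generated by the numbers $\max_{x\in\overline\Omega}k\cdot x$, $k\in\Lambda$. For $\varphi\in C(\Gamma)$ define
$$W[\varphi](t)=\sum_{p\in\mathcal R}\frac{\varphi(x_p)}{\sqrt{\gamma(x_p)}}\sum_{0\ne k\in\Lambda\cap\mathbb Rp}\Big(\frac{2\pi}{|k|}\Big)^{m/2}\mathsf t_k\big(p;g(x_p,\cdot)\big)\,e^{itk\cdot x_p-i\frac{\pi m}{4}\operatorname{sgn}(k\cdot p)} . \tag{1.2}$$
The terms decrease rapidly in $k$, by Theorem 2 below. Put $W(x,t)=W[\bar P(x,\cdot)](t)$.

**Theorem 1 (complete expansion).** *Let $\Omega$ be uniformly convex. There are integers $\ell_j$ and functions*
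$$u_{j\ell}(x,\theta,t)=\sum_{\nu\in\mathcal N}u_{j\ell\nu}(x,\theta)e^{i\nu t},$$
*with series converging absolutely in $C^\infty(\Omega\times\mathbb T^d)$, such that for every $J$, locally uniformly in $\Omega$,*
$$u_\varepsilon(x)=\sum_{j<J}\sum_{\ell\le \ell_j}\varepsilon^{j/2}(\log\varepsilon)^\ell\,u_{j\ell}\Big(x,\frac x\varepsilon,\frac1\varepsilon\Big)+O\big(\varepsilon^{J/2}|\log\varepsilon|^{\ell_J}\big).$$
*The coefficients with $j\le d-1$ are independent of $t$, except that $u_{d-1,0}$ is $W(x,t)$ plus a function independent of $t$. Moreover,*
$$u_\varepsilon(x)=\bar u(x)+\varepsilon^{(d-1)/2}\,W(x,1/\varepsilon)+O(\varepsilon|\log\varepsilon|^C). \tag{1.3}$$

The dependence on $t$ does occur. The function $W(\cdot,t)$ is the Poisson integral of an atomic measure. If $0\in\Omega$ and the tail at some $x_p$ depends on the phase, then the atom at $x_p$ is a nonconstant periodic function of $t$.

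For the classical problem $g=0$, this applies to the boundary corrector, whose datum is $\varepsilon\chi_n\partial_n\bar u$. For example, take a nonconstant laminate $A=a(y_1)I$ and $F=1$. The tail of $\chi^1$ in the first coordinate direction is $\chi^1(s)$, and $\partial_n\bar u\neq0$. So $u_\varepsilon$ contains an oscillating term of size $\varepsilon^{(d+1)/2}$, and no expansion $\sum\varepsilon^ju_j(x,x/\varepsilon)$ can hold to that order.

Call a continuous function on $S^{d-1}$ *conic at $p$* if it is smooth away from $p$ and smooth in polar coordinates $[0,1]\times S^{d-2}$ about $p$.

**Theorem 2 (structure of the tail).** *There are continuous linear operators $\mathcal T(n)$ on $C^\infty(\mathbb T^d)$ such that $\mathsf t_k(n;g)$ is the $k$-th Fourier coefficient of $\mathcal T(n)g$ for every $k\in\Lambda\cap\mathbb Rn$. As a function of $n$ with values in $C^\infty(\mathbb T^d)$,*
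$$\mathcal T(n)g=T_*(n)+\sum_{p\in\mathcal R}T_p(n),$$
*where $T_*$ is smooth, $T_p$ is conic at $p$, and every seminorm of $T_p$ is $O(H(p)^{-\infty})$. In particular $\bar g$ is Lipschitz.*

Put $g^*(x,\cdot)=\mathcal T(n(x))g(x,\cdot)$ and $\delta(x)=\operatorname{dist}(x,\Gamma)$.

**Theorem 3 (all smooth domains; sharp rates).**

*(a) In any smooth bounded domain, let $\bar Lv_\varepsilon=F$ with $v_\varepsilon=g^*(x,x/\varepsilon)$ on $\Gamma$. Then*
$$|u_\varepsilon(x)-v_\varepsilon(x)|\le C\varepsilon^{1/2}+\frac{C\varepsilon}{\varepsilon+\delta(x)} .$$

*(b) If $\Omega$ is uniformly convex and $2\le q<\infty$, then*
$$\|u_\varepsilon-\bar u\|_{L^q(\Omega)}^q\le C\varepsilon\quad(d\ge3),\qquad \|u_\varepsilon-\bar u\|_{L^q(\Omega)}^q\le C\varepsilon|\log\varepsilon|\quad(d=2).$$
*For $q=2$ neither bound can be improved.*

Kenig, Lin and Shen [KLS] reduced (1.1) to a problem for $\bar L$ whose datum involves the $\varepsilon$-dependent Dirichlet corrector of $\Omega$. In (a), the function $g^*$ is local and independent of $\varepsilon$.

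**Corollary 4 (eigenvalues).** *Let the equation be scalar, $A$ symmetric and $\Omega$ uniformly convex. Let $\lambda_0$ be a simple Dirichlet eigenvalue of $\bar L$ with normalized eigenfunction $\varphi$, and take $g=\chi_n\partial_n\varphi$ in (1.2). The corresponding eigenvalue of $L_\varepsilon$ is*
$$\lambda_\varepsilon=\lambda_0+\varepsilon\int_\Gamma\mathsf d(n)\,(n\cdot\bar An)(\partial_n\varphi)^2+\varepsilon^{\frac{d+1}2}W[n\cdot\bar A\nabla\varphi](1/\varepsilon)+O(\varepsilon^2|\log\varepsilon|^C).$$

**Proposition 5 (kinks).** *Let the equation be scalar with $A=aI$. Let $p\in\mathcal R$, let $e\perp p$ be a unit vector, and write $\bar A_{pe}=p\cdot\bar Ae$. For some constant $c_1$,*
$$\mathsf d(p\cos\alpha+e\sin\alpha)=\mathsf d(p)+c_1\alpha+|\alpha|\frac{(\bar A_{pp}\bar A_{ee}-\bar A_{pe}^2)^{1/2}}{\bar A_{pp}}\sum_{k\in\Lambda\cap\mathbb Rp}|k|\,|\mathsf t_k(p;\chi_p)|^2+O(\alpha^2).$$

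Thus $\mathsf d$ has a kink at $p$ exactly when the tail there depends on the phase. The laminate example shows that Lipschitz regularity is optimal.

The expansion in Theorem 1 is an interior one, and we do not determine which of its higher logarithmic coefficients vanish.

**Method.** We reduce (1.1) to a system on $\Gamma$ whose symbol acts on functions on $\mathbb T^d$, in the spirit of the lifting in [GM1]. The unknowns are chosen so that this symbol is invertible uniformly in the normal. Small divisors then appear only as conic singularities of the inverse. An iteration gains $\varepsilon^{1/2}|\log\varepsilon|$ at each step. In a convex domain it preserves a class of functions with expansions at all rational points simultaneously.

Bloch waves are a classical tool in homogenization (see [CV]). Stationary phase was used for oscillating data in [ASS], and (1.2) resembles the series in Hlawka's work on lattice points [Hl]. Proposition 5 uses the "second cell problem" of Choi–Kim and Feldman–Kim, in the form given in [FZ].

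## 2. Standard tools

Throughout, $h=\varepsilon^{1/2}$ is small, $\pi_n$ is the orthogonal projection onto $n^\perp$, and $a^\varepsilon(x)=a(x,x/\varepsilon)$.

**(F1) Maximum principle.** We have $\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\Gamma)}+C\|L_\varepsilon u\|_{L^\infty(\Omega)}$, uniformly in $\varepsilon$ [AL]. In a half-space, bounded continuous data have a unique bounded $L$-harmonic extension, with the analogous bound ([GM2]; see [SZ2, §2]). The same holds for $\bar L$.

**(F2) Layer potentials** [B, Gr, T]. Suppose $\widehat H$ is rational, homogeneous of degree $-j$ with $j\in\{1,2\}$, and smooth away from $0$. Then $\mathcal H\mu(x)=\int_\Gamma H(x-y)\mu(y)\,dy$ is a Poisson operator in the sense of [B]. Its interior trace is a classical pseudodifferential operator ($\Psi$DO) of order $1-j$, whose principal symbol depends on $x$ only through $n(x)$. If $j=1$ and $T$ is a classical $\Psi$DO of order $1$ on $\Gamma$, then the kernel of $\mathcal HT$ is smooth on $\Omega\times\Gamma$ and is $O(|x-y|^{-d})$.

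In normal coordinates, the kernel of a classical $\Psi$DO of order $s\in\{0,1\}$ has an expansion at the diagonal, with increasingly smooth remainders. The terms are homogeneous distributions of degrees $-m-s,-m-s+1,\dots$, and polynomials times $\log|w|$. Finally, $\|\bar Pw\|_{L^2(\Omega)}\asymp\|w\|_{H^{-1/2}(\Gamma)}$.

**(F3) Polyhomogeneous functions** [Me]. A smooth function on $(0,1]$ with values in a Fréchet space is *polyhomogeneous* if it has a termwise differentiable expansion
$$\Phi(\rho)\sim\sum_{j\ge0}\ \sum_{\ell\le K(j+1)}\Phi_{j\ell}\,\rho^j\log^\ell\rho\qquad(\rho\to0),$$
with integer exponents. For a fixed *index* $K$ these functions form a Fréchet space. Iterating the definition gives polyhomogeneous functions of several variables. The following operations preserve polyhomogeneity and are continuous, with a change of index:

- multiplication, and application of a smooth family of continuous linear maps;
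- substitution of monomials, such as $\Phi(\rho)\mapsto\Phi(\rho_1\rho_2^2)$;
- the push-forward
$$\Phi(\rho,\tau)\longmapsto\int_h^1\Phi(\rho,h/\rho)\,\frac{d\rho}\rho. \tag{2.1}$$

If $\Phi$ is smooth on $[0,1]^2$ with Taylor coefficients $\Phi_{ij}$, the only logarithmic terms in (2.1) are $-\Phi_{jj}h^j\log h$.

**Reduction to $F=0$.** The classical construction [BLP] gives $w_j\in C^\infty(\overline\Omega\times\mathbb T^d)$ such that $L_\varepsilon\sum_{j\le N}\varepsilon^jw_j^\varepsilon=F+O(\varepsilon^{N-1})$. Here $w_0=w_0(x)$ solves $\bar Lw_0=F$ and vanishes on $\Gamma$. By (F1), up to $O(\varepsilon^{N-1})$, the difference between $u_\varepsilon$ and this sum is the $L_\varepsilon$-harmonic function with data $g-\sum_{1\le j\le N}\varepsilon^jw_j$. By linearity we may assume $F=0$ from now on.

## 3. Reduction to the boundary

### 3.1 The fundamental solution

**Lemma 6.** *$L$ has a fundamental solution $G(y,y')=\mathcal G(y,y',y-y')$, where $\mathcal G(\theta,\theta',z)$ is periodic in $\theta,\theta'$, smooth for $z\ne0$, and has the following properties.*

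*(a) For bounded $z$, $|\partial_z^\alpha\mathcal G|\le C|z|^{3/2-d-|\alpha|}$. The Fourier transform in $z$ is smooth for $\zeta\ne0$ and is $O(|\zeta|^{-2})$. The same holds for all derivatives in $\theta,\theta'$.*

*(b) With $\bar G$ a fundamental solution of $\bar L$,*
$$\mathcal G=\bar G(z)+\sum_ic_i(\theta)H_i(z)+\sum_j\partial_j\bar G(z)\,\eta_j(\theta')+\mathcal K(\theta,\theta',z).$$
*The sums are finite, $c_i$ and $\eta_j$ are smooth matrices, and the $H_i$ are as in (F2), with $\widehat H_i$ of degree $-1$. The function $\rho^{-d}\mathcal K(\theta,\theta',z/\rho)$ is smooth for $z\ne0$, $\rho\ge0$, and its $j$-th Taylor coefficient in $\rho$ has parity $(-1)^j$ in $z$.*

*Proof.* Take a pseudodifferential parametrix $G_1$ of $L$, supported in $|y-y'|\le1$ and invariant under simultaneous integer translations. Then $L_yG_1=\delta_{y'}I-R$, where $R$ is smooth and has the same support and invariance properties.

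The operator $L(\zeta)=-(\nabla+i\zeta)\cdot A(\nabla+i\zeta)$ on $\mathbb T^d$ is invertible for $\zeta\notin\Lambda$. Put
$$R_\zeta(\theta,\theta')=\sum_{j\in\mathbb Z^d}e^{-i\zeta\cdot(\theta+j-\theta')}R(\theta+j,\theta'),\qquad X(\cdot,\theta',\zeta)=L(\zeta)^{-1}R_\zeta(\cdot,\theta').$$
Choose $\phi\in C_c^\infty$ with $\phi\ge0$, $\phi=1$ near $0$ and $\sum_{k\in\Lambda}\phi(\cdot+k)=1$. Let
$$\mathcal G_2(\theta,\theta',z)=(2\pi)^{-d}\int e^{i\zeta\cdot z}\phi(\zeta)X(\theta,\theta',\zeta)\,d\zeta .$$
Then $L_y[\mathcal G_2(y,y',y-y')]=R(y,y')$, so adding this kernel to $G_1$ gives a fundamental solution.

To describe $X$ near $\zeta=0$, split functions on $\mathbb T^d$ into constants and functions of mean zero. The mean-zero block of $L(\zeta)$ is invertible for small $\zeta$, and the other blocks vanish at $\zeta=0$. Also $\int R_0\,d\theta=I$. The Schur complement formula therefore gives
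$$X=\Phi(\theta,\zeta)\,\lambda(\zeta)^{-1}\,\Psi(\theta',\zeta)+\text{smooth}.$$
Here $\Phi,\Psi,\lambda$ are smooth and $\Phi=\Psi=I$ at $\zeta=0$. Moreover $\lambda=\lambda_2+\lambda_3+\cdots$, where $\lambda_2$ is the symbol of $\bar L$.

Thus $X$ has an expansion in rational homogeneous functions of degrees $j\ge-2$ and parity $(-1)^j$. The first two terms are
$$\lambda_2^{-1},\qquad \Phi_1\lambda_2^{-1}-\lambda_2^{-1}\lambda_3\lambda_2^{-1}+\lambda_2^{-1}\Psi_1,$$
where $\Phi_1,\Psi_1$ are linear in $\zeta$. Taking inverse Fourier transforms gives (b). When $d=2$, the integral of $\phi\lambda_2^{-1}$ is regularized by subtracting a constant, which $L$ annihilates.

Part (a) follows because $G_1$ has order $-2$ and $\mathcal G_2$ is smooth. ∎

### 3.2 The boundary system

Let $\bar S$, $\mathsf H_i$ and $\mathsf J_j$ be the interior traces of the potentials with kernels $\bar G$, $H_i$ and $\partial_j\bar G$. Since $\operatorname{Re}\lambda_2^{-1}\ge c|\zeta|^{-2}$, Plancherel's theorem shows that $\bar S$ is coercive on $H^{-1/2}(\Gamma)$. For $d=2$ this holds first for densities of mean zero, and then for all densities after adding a large multiple of $I$ to $\bar G$ and $G$. Hence $\bar S^{-1}$ is a classical $\Psi$DO of order $1$. Put $E=\varepsilon\bar S^{-1}$.

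We suppress the sums over $i,j$. The kernel
$$G_\varepsilon(x,y)=\varepsilon^{-1}\bar G(x-y)+c^\varepsilon(x)H(x-y)+\nabla\bar G(x-y)\eta^\varepsilon(y)+\varepsilon^{-m}\mathcal K\Big(\frac x\varepsilon,\frac y\varepsilon,\frac{x-y}\varepsilon\Big) \tag{3.1}$$
equals $\varepsilon^{-m}G(x/\varepsilon,y/\varepsilon)$, up to an additive constant when $d=2$. So $\int_\Gamma G_\varepsilon(\cdot,y)\mu(y)\,dy$ is $L_\varepsilon$-harmonic in $\Omega$. Its trace is
$$E^{-1}\mu+c\mathsf H\mu+\mathsf J\eta\mu+\mathsf K\mu,$$
where $c,\eta$ act by multiplication by $c^\varepsilon,\eta^\varepsilon$, and $\mathsf K$ comes from the last term of (3.1).

The first and third terms of (3.1) produce an $\bar L$-harmonic function. We take its trace $f=E^{-1}\mu+\mathsf J\eta\mu$ as a second unknown. The Dirichlet condition becomes
$$M_\varepsilon\binom\mu f:=\binom{\mu-E(f-\mathsf J\eta\mu)}{f+c\mathsf HE(f-\mathsf J\eta\mu)+\mathsf K\mu}=\mathbf g^\varepsilon,\qquad \mathbf g=\binom0g. \tag{3.2}$$
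The symbols of $\mathsf H$ and $\mathsf J$ are discontinuous at frequency zero. In (3.2) they occur only next to $E$, whose symbol vanishes there.

### 3.3 Decomposition into scales

Fix a radial $\psi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on the ball of radius $2+\operatorname{diam}\Omega$, and let $\beta=-z\cdot\nabla\psi$. On that ball,
$$1=\psi(z/\varepsilon)+\int_\varepsilon^1\beta(z/r)\,\frac{dr}r. \tag{3.3}$$

Call an $\varepsilon$-dependent operator on $\Gamma$ *elementary* if it has the form
$$Tb(x)=\big\langle\kappa(x,w;\varepsilon),\,b(\exp_x\varepsilon w)\big\rangle+\int_\varepsilon^1\frac\varepsilon r\,B_rb(x)\,\frac{dr}r,$$
$$B_rb(x)=r^{-m}\int_\Gamma B\Big(x,y,\frac{y-x}r;r,\frac\varepsilon r\Big)b(y)\,dy,$$
where:

- $\kappa$ is a distribution in $w\in T_x\Gamma$ with support in a fixed ball. In local orthonormal frames it is smooth in $x$ and polyhomogeneous in $\varepsilon$, with values in a fixed Sobolev space.
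- $B(x,y,z;r,\rho)$ is supported in a fixed ball in $z$. It is smooth in $x,y,z$ and $\rho\in[0,1]$, and polyhomogeneous in $r$.
- Neither has a logarithm in its term of order zero.

The *symbol* of $T$ is
$$\sigma(x,\xi)=\langle\kappa(x,w;0),e^{i\xi\cdot w}\rangle+\int_0^1\!\!\int_{T_x\Gamma}e^{i\xi\cdot w/\rho}B(x,x,w;0,\rho)\,dw\,d\rho. \tag{3.4}$$
This is the Fourier transform of the limiting kernel on the tangent plane. It depends on $\xi\in\mathbb R^d$ only through $\pi_n\xi$.

**Lemma 7.** *We have $M_\varepsilon=\sum_{l,l'\in\Lambda}e_l^\varepsilon T_{ll'}e_{l'}^\varepsilon$, with elementary $T_{ll'}$ whose data $\kappa,B$ decrease rapidly in $l,l'$. Their symbols $\sigma_{ll'}(n,\xi)$ depend on $x$ and $\Omega$ only through $n$, and are continuous. The function $\sigma_{ll'}(n,s\omega)$ is smooth in $n$, $s\ge0$ and unit $\omega\perp n$. Its derivatives grow at most polynomially in $s$ and decrease rapidly in $l,l'$.*

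*Proof.* Expand $c,\eta,\mathcal K$ in Fourier series. Apart from the identity, two kinds of operator occur.

The first kind is $\varepsilon T_1$, with $T_1$ a classical $\Psi$DO of order $1$. Split its kernel by (3.3). The kernel expansion in (F2) shows that $\varepsilon T_1$ is elementary, and (3.4) is the principal symbol of $T_1$.

The second kind has kernel $\varepsilon^{-m}\mathcal K_{ll'}((x-y)/\varepsilon)$ off the diagonal. Here (3.3) gives
$$B=\beta(z)\rho^{-d}\mathcal K_{ll'}(-z/\rho).$$
The remaining piece is a cutoff of a weakly singular kernel minus the kernel of a fixed $\Psi$DO of order $0$. After the substitution $y=\exp_x\varepsilon w$, the former is smooth in $(x,\varepsilon)$ with values in $L^1(dw)$, by Lemma 6(a). The latter is covered by (F2).

It remains to examine the second term of (3.4) for this kind. It equals $\int_0^1\widehat B(\xi/\rho;\rho)\,d\rho$, where $\widehat B$ is a Schwartz function on $n^\perp$. It is continuous in $\xi$, and smooth with bounded derivatives for $|\pi_n\xi|\ge1/2$. For $\xi=s\omega$ with $s\le1$ it equals
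$$s\int_0^1\widehat B(\omega/v;sv)\,dv+\int_s^1\rho\,\widehat B\Big(\frac s\rho\omega;\rho\Big)\frac{d\rho}\rho .$$
The first term is smooth. By (F3) the second is polyhomogeneous, and its logarithmic coefficients are multiples of
$$\int_{n^\perp}(\omega\cdot w)^{j+1}\,\partial_\rho^jB(w;0)\,dw.$$
These vanish by the parity in Lemma 6(b). So the second term is smooth too. ∎

## 4. Inverting the symbol

With $D=-i\nabla_\theta$, define operators on $C^\infty(\mathbb T^d)$ by
$$M(n,\xi)=\sum_{l,l'}e_l\,\sigma_{ll'}(n,\xi+D)\,e_{l'},\qquad M(n)=M(n,0).$$

**Lemma 8.** *Each $M(n)$ is invertible, and the inverses are equicontinuous on $C^\infty(\mathbb T^d)$ for $n\in S^{d-1}$.*

*Proof.* Fix $n$. For almost every small $\xi\in n^\perp$, the numbers $|\xi+\pi_nk|$ are bounded below by a negative power of $\langle k\rangle$. Take such a $\xi$ and put $q=|\xi+\pi_nD|$. The lower bound only ensures that $q^{-1}$ acts on $C^\infty$. No estimate below depends on it.

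In this proof $E,\mathsf H,\mathsf J,\mathsf K$ denote the corresponding symbols evaluated at $\xi+D$. Put $Z=c\mathsf H+\mathsf J\eta+\mathsf K$ and $S=E^{-1}+Z$. The operators $E$, $\mathsf H$, $\mathsf K$ and $Z$ are equicontinuous on $C^\infty$.

Restricting a kernel to $n^\perp$ integrates its Fourier transform along $n$. Since $G$ is a fundamental solution, we also have $L(\zeta)^{-1}=\sum e_l\widehat{\mathcal G}_{ll'}(\zeta+D)e_{l'}$ for $\zeta\notin\Lambda$. Hence
$$S=\frac1{2\pi}\int_{\mathbb R}L(\xi+tn)^{-1}\,dt,$$
with convergence by Lemma 6(a).

By ellipticity, $|\zeta+D|^{-1}L(\zeta)|\zeta+D|^{-1}$ is bounded and coercive on $L^2(\mathbb T^d)$, uniformly in $\zeta$. So is its inverse, which we call $Y_t$ when $\zeta=\xi+tn$. The multipliers $b_t=q^{1/2}|\xi+tn+D|^{-1}$ satisfy $\int b_t^2\,dt=\pi$. Therefore
$$\widetilde S:=q^{1/2}Sq^{1/2}=\frac1{2\pi}\int b_tY_tb_t\,dt$$
is bounded and coercive on $L^2$, uniformly in $n$ and $\xi$.

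Conjugating by the translation $\theta\mapsto\theta+v$ replaces $A$ by $A(\cdot+v)$ and fixes $b_t$. So the conjugates of $Y_t$, of $\widetilde S$ and of $\widetilde S^{-1}$ are smooth in $v$ in operator norm, with uniform bounds. Equivalently, all iterated commutators of $\widetilde S^{-1}$ with $D$ are uniformly bounded. Thus $\widetilde S^{-1}$ is uniformly bounded on every $H^s$, and
$$S^{-1}=q^{1/2}\widetilde S^{-1}q^{1/2}:H^{s+1}\to H^s$$
is uniformly bounded.

The equation $M(n,\xi)(\mu,f)=(g_1,g_2)$ is equivalent to
$$(I+EZ)\mu=g_1+E(g_2+c\mathsf Hg_1),\qquad f=g_2-c\mathsf H(\mu-g_1)-\mathsf K\mu .$$
Now $I+EZ=ES$ has the inverse $S^{-1}E^{-1}=I-S^{-1}Z$. So the operators $M(n,\xi)^{-1}$ are equicontinuous.

By Lemma 7, $M(n,\xi)$ is Lipschitz in $\xi$. The resolvent identity shows that the inverses converge as $\xi\to0$, and the limit inverts $M(n)$. ∎

**Lemma 9.** *We have $M(n)^{-1}=Q_*(n)+\sum_{p\in\mathcal R}Q_p(n)$ with $Q_p(p)=0$. The map $g\mapsto Q_*g$ is continuous from $C^\infty(\mathbb T^d)$ to $C^\infty(S^{d-1}\times\mathbb T^d)$. For each $N$, the maps $g\mapsto H(p)^NQ_pg$ are equicontinuous from $C^\infty(\mathbb T^d)$ to the $C^\infty(\mathbb T^d)$-valued functions conic at $p$.*

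*Proof.* Distinct rational directions satisfy
$$|p-p'|\ge \frac c{H(p)H(p')}. \tag{4.1}$$
Let $R$ be a large power of $2$, and let $\delta_R=cR^{-2}$ with $c$ small. Consider the caps about the points of height at most $2R$. Let $\|\cdot\|_{R,j}$ be the $C^j$ norm in polar coordinates on the caps of radius $2\delta_R$, plus the usual $C^j$ norm outside the caps of radius $\delta_R$. Then
$$\|b\|_{2R,j}\le C_jR^{C_j}\|b\|_{R,j},\qquad \|b\|_{R,j}\le C_jR^{C_j}\|b\|_\infty^{1/2}\|b\|_{R,2j}^{1/2}. \tag{4.2}$$

Let $\Pi_R$ project onto the modes $|k|\le R$. Let $M_R(n)$ be the sum defining $M(n)$, truncated to $|l|,|l'|\le R$ and restricted to the range of $\Pi_R$. It is a rectangular matrix with values in the range of $\Pi_{3R}$. By Lemma 7, each $\|M_R\|_{R,j}$ is polynomially bounded in $R$, and $(M-M_R)\Pi_R=O(R^{-\infty})$ from $L^2$ to every $H^s$.

Lemma 8 now gives $\|M_Rv\|_{L^2}\ge cR^{-C}\|v\|_{L^2}$. Hence the left inverse $X_R=(M_R^*M_R)^{-1}M_R^*$ is continuous in $n$ and polynomially bounded in each norm $\|\cdot\|_{R,j}$.

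Let $v=M(n)^{-1}g$. By Lemma 8, $(1-\Pi_R)v=O(R^{-\infty})$ in $C^\infty$, uniformly in $n$. So
$$X_Rg=\Pi_Rv+X_R(M-M_R)\Pi_Rv+X_RM(1-\Pi_R)v=v+O(R^{-\infty}).$$
By (4.2), $b_R=X_Rg-X_{R/2}g$ is $O(R^{-\infty})$ in every norm $\|\cdot\|_{R,j}$, with values in any $H^s$. For the first value of $R$ put $b_R=X_Rg$, so that $v=\sum_Rb_R$.

Let $\phi_{p,R}$ be a cutoff to the cap about $p$, equal to $1$ on the smaller cap. Define
$$Q_pg=\sum_{R:\,2R\ge H(p)}\phi_{p,R}\,\big(b_R-b_R(p)\big).$$
After these pieces are removed, what remains of $b_R$ is smooth on the sphere and is $O(R^{-\infty})$ in $C^\infty$. Its sum over $R$ defines $Q_*g$. Each estimate used only finitely many derivatives of $g$. ∎

Define $\mathcal T(n)g$ to be the second component of $M(n)^{-1}(0,g)$. Lemma 9 gives the decomposition in Theorem 2. The connection with the tail is proved in §5.2.

## 5. An approximate solution in any smooth domain

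### 5.1 The iteration

An *amplitude* is a function $a=\sum_ka_k(x;h)e_k(\theta)$ on $\Gamma\times\mathbb T^d$. For $q\in\{1,\infty\}$, write $a\in\mathcal B^q$ if
$$\|(h\nabla)^\alpha a_k\|_{L^q(\Gamma)}\le C_{\alpha,N}\langle k\rangle^{-N}\quad\text{for all }\alpha,N,\text{ uniformly in }h.$$

Split an elementary operator at the scale $r=h$:
$$T(e_k^\varepsilon b)=e_k^\varepsilon N_kb+F_kb,\qquad F_kb=\int_h^1\frac\varepsilon r\,B_r(e_k^\varepsilon b)\,\frac{dr}r .$$
Lift $T$ and $M_\varepsilon$ to amplitudes by
$$\widetilde Ta=\sum_k(N_ka_k)e_k+\Big(\sum_kF_ka_k\Big)e_0,\qquad \widetilde M=\sum_{l,l'} e_l\widetilde T_{ll'}e_{l'}.$$
Then $(\widetilde Ma)^\varepsilon=M_\varepsilon a^\varepsilon$ exactly.

Write $\exp_x(rw)=x+rw+r^2\,\mathrm{II}(x,w,r)$, with $\mathrm{II}$ smooth. Put $\rho=\varepsilon/r$ and $\tau=h/\rho$, so that $r=h\tau=\rho\tau^2$. Then
$$N_kb(x)=\big\langle\kappa,\,e^{ik\cdot w+i\varepsilon k\cdot\mathrm{II}}\,b(\exp_x\varepsilon w)\big\rangle+\int_h^1I(\rho)\,d\rho, \tag{5.1}$$
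where $I(\rho)=e_{-k}^\varepsilon B_r(e_k^\varepsilon b)(x)$. For small $r$,
$$I(\rho)=\int_{T_x\Gamma}e^{ik\cdot w/\rho}\,B^\flat(x,w;r,\rho)\,e^{i\tau^2k\cdot\mathrm{II}}\,b(\exp_xh\tau w)\,dw. \tag{5.2}$$
Here $B^\flat$ is $B$ in these coordinates times the Jacobian, so $B^\flat=B(x,x,w;0,\rho)+O(r^{3/4})$.

Regularize the inverse symbol by setting, with $n=n(x)$,
$$Q^h(x)=Q_*(n)+\sum_p\Big(1-\psi\Big(\frac{n-p}h\Big)\Big)Q_p(n).$$
By Lemma 9, as operators on $C^\infty(\mathbb T^d)$,
$$Q^h-M(n)^{-1}=O(h),\qquad (h\nabla)^\alpha Q^h=O(h)\quad(|\alpha|\ge1). \tag{5.3}$$
The first difference is $o(h)$ when $n\notin\mathcal R$, by dominated convergence in $p$. Put $\mathcal E=I-\widetilde MQ^h$.

**Lemma 10.** *(a) $\widetilde M$ and $Q^h$ preserve $\mathcal B^1$ and $\mathcal B^\infty$, and $\mathcal E$ maps $\mathcal B^\infty$ to $h|\log h|\,\mathcal B^\infty$.*

*(b) $\mathcal E\mathbf g(x,\cdot)=O(h)$ in $C^\infty(\mathbb T^d)$, uniformly in $x$. It is $o(h)$ if $n(x)\notin\mathcal R$.*

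*Proof.* All constants below grow polynomially in $k$ and decrease rapidly in $l,l'$, so the sums over these indices converge.

(a) In $F_k$, each $h\nabla_x$ falls on the kernel and costs $h/r\le1$. Also $\int_h^1\varepsilon r^{-2}dr\le h$. By Schur's test, $(h\nabla)^\alpha F_k=O(h)$ on $L^1$ and on $L^\infty$.

In (5.2), written in a local frame, $h\nabla_x$ applied to $e^{ik\cdot w/\rho}$ gives a factor $O(\tau)$. Minkowski's inequality then shows that $N_k$ is bounded in both classes. For $Q^h$ use (5.3).

Now let $b$ and all $(h\nabla)^\alpha b$ be bounded. The product of the last two factors in (5.2) is $b(x)+O(\tau)$, also after applying $(h\nabla_x)^\alpha$. The first term of (5.1) is $\langle\kappa(x,w;0),e^{ik\cdot w}\rangle b(x)+O(h)$ in the same sense. We have
$$\int_h^1\tau\,d\rho=h|\log h|,\qquad\int_h^1\tau^2\,d\rho\le h,\qquad\int_\varepsilon^1r^{3/4}\,d\rho\le4h^{3/2}. \tag{5.4}$$
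Hence $N_kb=\sigma^h(x,k)b+O(h|\log h|)$, together with all $h\nabla$ derivatives. Here $\sigma^h$ is (3.4) with the integral restricted to $\rho\ge h$.

Moreover $\sigma^h-\sigma=O(h)$, and $(h\nabla)^\alpha\sigma^h=O(h|\log h|)$ for $|\alpha|\ge1$. With (5.3) and the Leibniz rule, this proves the claim about $\mathcal E$.

(b) Let $b$ be the $k$-th coefficient of $Q^h\mathbf g$. By (5.3), $\nabla b$ and its $h\nabla$ derivatives are bounded. So the error in the first term of (5.1) is now $O(h^{3/2})$. Put
$$I_0(\rho)=\int e^{ik\cdot w/\rho}B(x,x,w;0,\rho)\,b(x)\,dw.$$
For $\rho\ge h$ we have $|I-I_0|\le C(r^{3/4}+\tau^2)$. For $\rho\le h$ both functions are bounded. By (5.3) and (5.4), the total error is $O(h)$.

If $k=0$, then $|I-I_0|\le Cr^{3/4}$ on all of $[\varepsilon,1]$, and $N_0b$ and $F_0b$ belong to the same mode. Their combined error is $O(h^{3/2})$.

If $k\ne0$ and $n(x)\notin\mathcal R$, then $\pi_nk\ne0$. For fixed $s>0$, both $I(hs)$ and $I_0(hs)$ tend to $0$ by the Riemann–Lebesgue lemma. Substituting $\rho=hs$ and using dominated convergence gives $o(h)$. ∎

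Fix a large integer $J$ and define
$$a=\binom\mu f=Q^h\sum_{j<J}\mathcal E^j\mathbf g. \tag{5.5}$$
By Lemma 10, $a\in\mathcal B^\infty$ and, in $C^\infty(\mathbb T^d)$,
$$f(x,\cdot)-g^*(x,\cdot)=O(h)\ \text{ uniformly in }x,\qquad\text{and is }o(h)\ \text{ if }n(x)\notin\mathcal R. \tag{5.6}$$

Since $\widetilde Ma=\mathbf g-\mathcal E^J\mathbf g$, the function $a^\varepsilon$ solves (3.2) up to $O(h^{J-3})$ in $C^1(\Gamma)$. So the potential $\int_\Gamma G_\varepsilon\mu^\varepsilon$ has trace $g^\varepsilon+O(h^{J-5})$. By (F1) it equals $u_\varepsilon+O(h^{J-5})$. Using (3.1) and the first row of (3.2), we obtain, uniformly in $\Omega$,
$$\begin{aligned}u_\varepsilon={}&\bar Pf^\varepsilon+\varepsilon\,c^\varepsilon\,\mathcal H\bar S^{-1}(f^\varepsilon-\mathsf J\eta^\varepsilon\mu^\varepsilon)\\&+\int_\Gamma\varepsilon^{-m}\mathcal K\Big(\frac x\varepsilon,\frac y\varepsilon,\frac{x-y}\varepsilon\Big)\mu^\varepsilon(y)\,dy+O(h^{J-5}).\end{aligned} \tag{5.7}$$

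### 5.2 Proofs of Theorems 2 and 3

*Theorem 3(a).* For $\delta(x)\ge\varepsilon$, the second and third terms of (5.7) have kernels $O(\varepsilon|x-y|^{-d})$ and bounded densities. For $\delta(x)\le\varepsilon$, both $u_\varepsilon$ and $\bar Pf^\varepsilon$ are bounded. Hence
$$|u_\varepsilon-\bar Pf^\varepsilon|\le \frac{C\varepsilon}{\varepsilon+\delta}. \tag{5.8}$$
Now use (5.6) and (F1). ∎

*Theorem 2.* It remains to identify the tail. Let $\Omega$ be the unit ball and $g=g(\theta)$. Given $n$ and $s$, choose $\varepsilon\to0$ along a sequence with $(1/\varepsilon-s)n\to0$ modulo $\mathbb Z^d$. Put $x=n+\varepsilon(y-sn)$.

By local boundary regularity and (F1), $u_\varepsilon$ converges to the bounded $L$-harmonic function $V$ in $\{y\cdot n<s\}$ with data $g$. Likewise $v_\varepsilon$ converges to the bounded $\bar L$-harmonic function $\bar V$ with data $\mathcal T(n)g$. Theorem 3(a) gives $|V-\bar V|\le C/(1+s-y\cdot n)$.

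The contribution of the mode $e_k$ to $\bar V$ decays with depth if $\pi_nk\ne0$. Otherwise $e_k$ equals the constant $e^{i(k\cdot n)s}$ on the boundary. Summing over $k$ proves the formula. ∎

*Theorem 3(b).* Since $u_\varepsilon-\bar u$ is bounded, it suffices to take $q=2$. By (a), $\|u_\varepsilon-v_\varepsilon\|_{L^2}\le Ch$. Also
$$v_\varepsilon-\bar u=\bar Pw,\qquad w=\sum_{k\ne0}g_k^*e_k^\varepsilon,$$
and the Lipschitz norms of the $g^*_k$ decrease rapidly. By (F2), we must estimate $\|be_k^\varepsilon\|_{H^{-1/2}}$ for $\|b\|_{\rm Lip}\le1$, with constants polynomial in $k$.

Suppose $m\ge2$. Put $\varrho=(|\pi_nk|^2+\varepsilon)^{1/2}$. By uniform convexity, $\varrho\ge c(h+\operatorname{dist}(x,\{x_{\pm k/|k|}\}))$. The tangent field $X=\varepsilon\varrho^{-2}be_k^\varepsilon\,\pi_nk$ satisfies
$$be_k^\varepsilon=-i\operatorname{div}_\Gamma X+O(\varepsilon\varrho^{-2}),\qquad \|X\|_{L^{3/2}}\le C\varepsilon,\qquad|\nabla X|\le C.$$
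Thus $\|X\|_{H^{1/2}}^2\le C\|X\|_{L^{3/2}}\|X\|_{W^{1,3}}\le C\varepsilon$. Since also $\|\varepsilon\varrho^{-2}\|_{L^2}\le Ch$, we get $\|be_k^\varepsilon\|_{H^{-1/2}}\le Ch$.

Suppose $m=1$, and let $c_j$ be the Fourier coefficients of $be_k^\varepsilon$ in arclength. Split $\Gamma$ into four arcs, on each of which the first or the second derivative of $k\cdot x$ is bounded away from zero. Van der Corput's lemma gives $|c_j|\le Ch$ for $|j|\le c/\varepsilon$. Using Parseval's identity for the other $j$, we obtain $\sum\langle j\rangle^{-1}|c_j|^2\le C\varepsilon|\log\varepsilon|$.

We turn to sharpness. If $g$ depends on $\theta$, equidistribution gives $\|g^\varepsilon-\bar g\|_{L^2(\Gamma)}\ge c$ for small $\varepsilon$. Since $|\nabla u_\varepsilon|\le C/\varepsilon$ and $\bar u$ is continuous, a layer of width $c\varepsilon$ gives $\|u_\varepsilon-\bar u\|_{L^2}^2\ge c\varepsilon$.

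Now let $d=2$ and $0\in\Omega$, and suppose that the tail at some $x_p$ depends on the phase. For Lipschitz $\varphi$,
$$\int_\Gamma\varphi w=h\,W[\varphi](1/\varepsilon)+O(\varepsilon|\log\varepsilon|\,\|\varphi\|_{\rm Lip}).$$
To see this, freeze the amplitude at each stationary point and integrate the remainder by parts outside distance $h$.

Take $\varphi=-\log(|x-x_p|+h^{1/2})$, for which $\|\varphi\|_{H^{1/2}}^2\le C|\log\varepsilon|$. By (4.1),
$$W[\varphi](t)=|\log\varepsilon|\,c_p(t)+O(1),$$
where $c_p$ is a nonzero periodic function. Therefore $\limsup\|w\|_{H^{-1/2}}^2/(\varepsilon|\log\varepsilon|)>0$. By (F2) and (a), the same holds for $\|u_\varepsilon-\bar u\|^2_{L^2}$. ∎

## 6. The complete expansion

From now on $\Omega$ is uniformly convex.

### 6.1 A class of amplitudes

Let $\mathcal S=C^\infty(\Gamma;\mathcal S(\mathbb R^d))$. For $p\in\mathcal R$, let $\mathcal A_p$ consist of the functions
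$$b(x;h)=\int_h^1U\Big(x,\frac{x-x_p}\rho;\rho,\frac h\rho\Big)\frac{d\rho}\rho, \tag{6.1}$$
where the *profile* $U(x,z;\rho,\tau)$ is polyhomogeneous in $(\rho,\tau)$ with values in $\mathcal S$. Call $b$ *regular* if it is polyhomogeneous in $h$ with values in $C^\infty(\Gamma)$.

Let $\mathcal A$ consist of the amplitudes
$$\sum_{k\in\Lambda}\sum_{p\in\mathcal R}\sum_{\nu\in\mathcal N}e^{i\nu/\varepsilon}\,b_{kp\nu}(x;h)\,e_k(\theta),\qquad b_{kp\nu}\in\mathcal A_p,$$
whose profiles have a common index and satisfy
$$\sum_{k,p,\nu}\big(\langle k\rangle H(p)\big)^N\|U_{kp\nu}\|<\infty \tag{6.2}$$
for every $N$ and every seminorm. Let $\mathcal A'$ be the subclass in which only $\nu=0$ occurs.

**Convention.** In Lemmas 11–13, each assertion of membership includes an estimate. Every seminorm of the resulting profile is bounded by seminorms of the data times a polynomial in $|k|$ and the heights involved. The resulting index does not depend on these parameters. In the proofs, such polynomial factors arise only from derivatives of phases, dilation by $|k|$, and cutoffs separating rational points, which are controlled by (4.1). Operations with these bounds preserve (6.2).

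**Lemma 11.**

*(a) Regular functions belong to every $\mathcal A_p$. If $b\in\mathcal A_p$ and $\phi\in C^\infty(\Gamma)$ vanishes within distance $\delta_0$ of $x_p$, then $\phi b$ is regular, with bounds polynomial in $1/\delta_0$.*

*(b) If $U$ is a profile, then $U(x,(n(x)-p)/\rho;\rho,\tau)$ equals a profile evaluated at $z=(x-x_p)/\rho$. For $k\ne0$, $U(x,\pi_{n(x)}k/\rho;\rho,\tau)$ is a sum of two such expressions, centered at $x_{\pm k/|k|}$.*

*(c) Let $C$ be polyhomogeneous in four variables with values in $C^\infty(\Gamma;\mathcal S(\mathbb R^{2d}))$. Then*
$$\int_h^1\!\!\int_h^1C\Big(x,\frac{x-x_p}\rho,\frac{x-x_q}{\rho'};\rho,\frac h\rho,\rho',\frac h{\rho'}\Big)\frac{d\rho}\rho\frac{d\rho'}{\rho'}\in\mathcal A_p+\mathcal A_q .$$
*In particular $\mathcal A_p\mathcal A_q\subset\mathcal A_p+\mathcal A_q$.*

*Proof.* (a) A regular $b$ has the profile $\beta_1(\rho)\psi(\rho z)b(x;\rho\tau)$, where $\beta_1\in C_c^\infty(\frac12,1)$ and $\int\beta_1\,d\rho/\rho=1$.

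For the second claim, the maps $U\mapsto\phi(x)U(x,(x-x_p)/\rho)$ from $\mathcal S$ to $C^\infty(\Gamma)$ depend smoothly on $\rho\in[0,1]$ and vanish to infinite order at $\rho=0$. Each derivative is bounded by a power of $1/\delta_0$. Apply (2.1).

(b) The maps $n(x)-p$ and $\pi_{n(x)}k/|k|$ vanish only at the stated points. Their differentials there are uniformly injective, by uniform convexity. Near such a zero $x_0$, extend the map to a local diffeomorphism of $\mathbb R^d$. By Taylor's formula it equals $J(x)(x-x_0)$ with $J(x)$ invertible. So $U(x,J(x)z)$, or $U(x,|k|J(x)z)$ in the second case, is a profile after a cutoff in $x$.

Away from the zeros, the function is smooth in $x$ and vanishes to infinite order in $\rho$. Multiplying it by $\psi(\rho z)$ makes it a profile without changing its values.

(c) Suppose $p=q$. By symmetry consider the region $\rho\le\rho'$, and put $\sigma=\rho/\rho'$. Its contribution has the profile
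$$\int_\rho^1C(x,z,\sigma z;\rho'\sigma,\tau,\rho',\sigma\tau)\,\frac{d\rho'}{\rho'} .$$
The integrand is polyhomogeneous in $(\rho',\sigma,\tau)$ with values in $\mathcal S$, so (2.1) applies.

If $p\ne q$, use a partition of unity to reduce to the case where $x$ stays away from one of the two points, say $x_q$. As in (a), integrating in $\rho'$ then gives a polyhomogeneous function of $(h,\rho,\tau)$ with values in $\mathcal S$. Substitute $h=\rho\tau$. ∎

It follows that **$Q^h$ preserves $\mathcal A$ and $\mathcal A'$**. Indeed, a conic function can be written as $\widetilde Q(|n-p|,(n-p)/|n-p|)$ with $\widetilde Q$ smooth. By (3.3), its product with $1-\psi((n-p)/h)$ is
$$\int_h^1U\Big(\frac{n-p}\rho;\rho\Big)\frac{d\rho}\rho,\qquad U(z;\rho)=\beta(z)\widetilde Q(\rho|z|,z/|z|).$$
So the matrix entries of the $p$-th term of $Q^h$ lie in $\mathcal A_p$, by Lemma 11(b). By Lemma 9, each seminorm of the $(k,k')$ entry is at most $C(\langle k\rangle H(p))^{-N}\langle k'\rangle^{N'}$, for any $N$ and a suitable $N'$. Lemma 11(c) gives the claim.

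### 6.2 Action of elementary operators

**Lemma 12.** *Let $b\in\mathcal A_p$. Then $N_0b$ and $F_0b$ lie in $\mathcal A_p$. For $k\ne0$ and $q=k/|k|$, we have $N_kb\in\mathcal A_p+\mathcal A_q+\mathcal A_{-q}$.*

*Proof.* Represent $b$ by (6.1) with variables $\rho'$ and $\tau'=h/\rho'$, and put $z'=(x-x_p)/\rho'$.

In the first term of (5.1), the vector argument of $U$ is $z'+\rho'\tau'^2(w+\varepsilon\,\mathrm{II})$, and $\varepsilon=(\rho'\tau')^2$. Pairing with $\kappa$ therefore gives a profile.

In (5.2), the vector argument is $z'+\tau\tau'(w+r\,\mathrm{II})$, with $r=\rho\tau^2$. Apart from $e^{ik\cdot w/\rho}$, the integrand is smooth and compactly supported in $w$, Schwartz in $z'$, and polyhomogeneous in $(\rho,\tau,\rho',\tau')$. So the $w$-integral is a Schwartz function of $(\pi_nk/\rho,z')$. For $k\ne0$ apply Lemma 11(b) and (c). For $k=0$ integrate in $\rho$ by (2.1), and substitute $h=\rho'\tau'$.

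For $F_0$ we use the following fact. If $C\in\mathcal S$, then
$$r^{-m}\int_\Gamma C\Big(y,\frac{y-x}r\Big)dy\quad\text{is smooth in }(x,r)\in\Gamma\times[0,1], \tag{6.3}$$
continuously in $C$. This follows by substituting $y=\exp_xrw$ near $x$. The rest of the integral vanishes to infinite order at $r=0$.

Now
$$F_0b=\int_h^1\!\!\int_h^1\frac\varepsilon r\,r^{-m}\int_\Gamma B\Big(x,y,\frac{y-x}r;r,\frac\varepsilon r\Big)U\Big(y,\frac{y-x_p}\rho;\rho,\frac h\rho\Big)dy\,\frac{d\rho}\rho\frac{dr}r,$$
where $r$ and $\rho$ are independent variables and $\varepsilon/r=r(h/r)^2$.

In the region $r\le\rho$, put $\sigma=r/\rho$ and $z=(x-x_p)/\rho$. The vector argument of $U$ is $z+\sigma(y-x)/r$. By (6.3), the integrand of the two outer integrals is polyhomogeneous in $(\rho,\sigma,h/r)$ with values in $\mathcal S$. Integrate in $r$ with $\sigma\cdot(h/r)=h/\rho$ fixed. By (2.1) the result is a profile at scale $\rho$.

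In the region $\rho\le r$, put $\sigma=\rho/r$ and $z=(x-x_p)/r$. The vector argument of $B$ is $\sigma(y-x_p)/\rho-z$, and $r^{-m}=\sigma^m\rho^{-m}$. Apply (6.3) at $x_p$ and integrate in $\rho$ in the same way. The result is a profile at scale $r$. ∎

The next lemma is the step of the iteration that creates the phases $e^{i\nu/\varepsilon}$.

**Lemma 13.** *Let $b\in\mathcal A_p$, $k\ne0$ and $q=k/|k|$.*

*(a) We have $F_kb=\sum_\pm e^{ik\cdot x_{\pm q}/\varepsilon}b_\pm+b_\infty$, where $b_\pm\in\mathcal A_{\pm q}$, and $b_\infty$ is regular and $O(h^\infty)$. Moreover $\|(h\nabla)^\alpha F_kb\|_{L^1}=O(h^{m+1/2})$.*

*(b) If $\varphi$ is regular, then*
$$\int_\Gamma\varphi\,e_k^\varepsilon b=h^m\sum_\pm e^{ik\cdot x_{\pm q}/\varepsilon}c_\pm(h)+c_\infty(h),$$
*with $c_\pm,c_\infty$ polyhomogeneous and $c_\infty=O(h^\infty)$. Also $\int_\Gamma\varphi b$ is polyhomogeneous.*

*Proof.* (a) Take cutoffs $\phi_\pm$ at $x_{\pm q}$ of radius $\delta_0=c/(|k|H(p))$. By (4.1), $x_p$ is either the center of such a cutoff or at distance at least $2\delta_0$ from the center. So $\phi_\pm b\in\mathcal A_{\pm q}$ by Lemma 11(a).

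On the support of $1-\phi_+-\phi_-$, the tangential gradient of $k\cdot y$ has length at least $c\delta_0$. Each $y$-derivative of $b$, or of the kernel of $F_k$, costs $1/h$. So each integration by parts gains $h\delta_0^{-C}$. This part is therefore $O(h^\infty)$ together with all derivatives in $x$ and $h$. It is $b_\infty$.

Consider $\phi_+b$, with profile $U$. The other sign is treated in the same way. Choose a Morse chart $y(s)$ at $x_q$, so that
$$k\cdot y(s)=k\cdot x_q-|k||s|^2$$
near $s=0$. These charts can be chosen with bounds uniform in $q$. Extend $y$ to a map $\mathbb R^m\to\Gamma$ with bounded derivatives, and let $j(s)$ be the Jacobian times a cutoff to the chart. Put
$$Y(s,h)=\frac{y(hs)-x_q}h,\qquad \tilde b(s;h)=j(hs)\int_h^1U\Big(y(hs),\frac h\rho Y;\rho,\frac h\rho\Big)\frac{d\rho}\rho .$$
Substituting $y=y(hs)$ gives
$$F_k(\phi_+b)=e^{ik\cdot x_q/\varepsilon}\int_h^1r\tau^{m+2}\,\Theta\Big(x,\frac{x-x_q}r;r,\tau\Big)\frac{dr}r,\qquad \tau=\frac hr,$$
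where, with $h=r\tau$,
$$\Theta(x,z;r,\tau)=\int_{\mathbb R^m}e^{-i|k||s|^2}B\big(x,y(hs),\tau Y-z;r,r\tau^2\big)\,\tilde b(s;h)\,ds. \tag{6.4}$$

We show that $\Theta$ is a profile. For fixed $s$, the product $B\tilde b$ in (6.4) is a profile by (F3). The functions $y(hs)$, $j(hs)$ and $Y(s,h)$ satisfy
$$|\partial_h^i\partial_s^\alpha(\cdot)|\le C_{i\alpha}\langle s\rangle^{i+1}\qquad(0\le h\le1).$$
A given profile seminorm involves finitely many derivatives in the scale variables and one polynomial weight in $z$. Hence for each seminorm there is an $N$, *independent of $\alpha$*, such that
$$\|\partial_s^\alpha(B\tilde b)\|\le C_\alpha\langle s\rangle^N .$$
Repeated integration by parts against $e^{-i|k||s|^2}$ now makes (6.4) converge in the space of profiles.

Finally, the integrand at scale $r$ has $L^1(\Gamma)$ norm at most
$$Cr^{m+1}\tau^{m+2}|\log h|^C=Ch^{m+1}\tau|\log h|^C,$$
and the same holds after applying $(h\nabla)^\alpha$. Integrating in $dr/r$ gives the $L^1$ bound.

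(b) The first claim follows by the same proof, with the kernel replaced by $\varphi(y;h)$. The second follows from (6.1), (6.3) and (2.1). ∎

### 6.3 Proof of Theorem 1

*Existence of the expansion.* The numbers $k\cdot x_{\pm k/|k|}$ belong to $\mathcal N$. By Lemmas 12 and 13(a), $\widetilde M$ preserves $\mathcal A$. So does $Q^h$, and $\mathbf g\in\mathcal A'$. Therefore the amplitude $a$ in (5.5) belongs to $\mathcal A$.

In the three explicit terms of (5.7), replace the fast variable $x/\varepsilon$ of the interior point by an independent variable $\theta$. Call the result $\mathcal U_J(x,\theta;\varepsilon)$. For $x$ in a compact subset of $\Omega$, all the kernels are smooth in $x,\theta,y$, in the fast variable of $y$, and in $\varepsilon\ge0$. This follows from (F2) and Lemma 6(b). The kernels of the second and third terms contain a factor $\varepsilon$.

Expand the dependence on $y/\varepsilon$ in Fourier series and apply Lemma 13(b), with $(x,\theta)$ as parameters. By (6.2),
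$$\mathcal U_J=\sum_{\nu\in\mathcal N}e^{i\nu/\varepsilon}\,c_{J\nu}(x,\theta;h).$$
The series converges absolutely in the space of polyhomogeneous functions of $h$ with values in $C^\infty(\Omega\times\mathbb T^d)$. So $\mathcal U_J$ has a complete expansion of the required form.

By Lemma 10, $\mathcal U_{J+1}-\mathcal U_J=O(h^{J-1})$. An almost periodic function that tends to zero at infinity vanishes identically. Hence the coefficients of $\mathcal U_J$ and $\mathcal U_{J+1}$ agree at all orders $j<J-1$. Their common values define the $u_{j\ell}$, and (5.7) proves the expansion.

*The first terms.* Let $a'=(\mu',f')$ be given by (5.5) with all $F_k$, $k\ne0$, deleted from $\widetilde M$. Then $a'\in\mathcal A'$ by Lemma 12. Every term of $a-a'$ contains a factor $F_k$ with $k\neq0$. By Lemmas 13(a) and 10(a),
$$a-a'\in h^{m+1/2}\mathcal B^1 .$$
So, for smooth $\varphi$, the zero mode gives $\int\varphi f_0=\int\varphi f_0'+o(h^m)$, and $\int\varphi f'_0$ is polyhomogeneous in $h$.

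For $k\ne0$, use the Morse charts at the two stationary points $x_p$, $p=\pm k/|k|$. Since $f\in\mathcal B^\infty$, the rest of $\Gamma$ contributes $O(h^\infty)$, and $s\mapsto f_k(y(hs);h)$ has bounded derivatives of all orders. By (5.6) and Theorem 2, this function converges locally uniformly to the constant
$$g_k^*(x_p)=\mathsf t_k(p;g(x_p,\cdot)).$$
After integration by parts we may pass to the limit in the $s$-integral, which becomes a Fresnel integral. The convergence is dominated in $k$. Summing over $k$ gives
$$\int_\Gamma\varphi f^\varepsilon=\int_\Gamma\varphi f_0'+h^m\,W[\varphi](1/\varepsilon)+o(h^m). \tag{6.5}$$

The other two terms of (5.7) carry a factor $\varepsilon$. By the same argument they are polyhomogeneous up to $O(h^{m+2})$. Comparing coefficients proves the statement about $j\le d-1$.

Finally, the points $x_p$ form a null set, so (5.6) gives $\int\varphi f_0=\int\varphi\bar g+o(h)$. The polyhomogeneous function $\int\varphi f_0'-\int\varphi\bar g$ is thus $o(h)$, and hence $O(h^2|\log h|^C)$. The error in (6.5) has an expansion too, so it is $O(h^{m+1}|\log h|^C)$. Therefore
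$$\int_\Gamma\varphi f^\varepsilon=\int_\Gamma\varphi\bar g+\varepsilon^{m/2}\,W[\varphi](1/\varepsilon)+O(\varepsilon|\log\varepsilon|^C). \tag{6.6}$$
Taking $\varphi=\bar P(x,\cdot)$ and using (5.8) gives (1.3). ∎

## 7. Eigenvalues and kinks

*Proof of Corollary 4.* Let $\vartheta_\varepsilon$ be $L_\varepsilon$-harmonic with data $\chi_n^\varepsilon\partial_n\varphi$. Osborn's estimate and the two-scale expansion give the standard formula
$$\lambda_\varepsilon=\lambda_0-\varepsilon\lambda_0\int_\Omega\vartheta_\varepsilon\varphi+O(\varepsilon^2);$$
see [MV] and [Z2, §§2–3]. The third-order homogenized term is absent for a symmetric scalar equation.

Since $|\varphi|\le C\delta$, (5.8) and Green's formula give
$$\lambda_0\int_\Omega\vartheta_\varepsilon\varphi=\int_\Omega(\bar Pf^\varepsilon)\,\bar L\varphi+O(\varepsilon)=-\int_\Gamma f^\varepsilon\,n\cdot\bar A\nabla\varphi+O(\varepsilon).$$
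Now apply (6.6). ∎

*Proof of Proposition 5.* Let $n=p\cos\alpha+e\sin\alpha$. On $\mathbb T^d\times(0,\infty)$ put
$$D_\alpha=\nabla_\theta-n\,\partial_t,\qquad\mathcal Q(V,V')=\iint a\,D_\alpha V\cdot D_\alpha V' .$$
Let $\mathsf e_\alpha(g)$ be the minimum of $\mathcal Q(V,V)$ subject to $V|_{t=0}=g$. Prange's formula [P], in the form given in [Mo, §2.5], states that for irrational $n$,
$$(n\cdot\bar An)\,\mathsf d(n)=\int_{\mathbb T^d}a\chi_n(1-\partial_n\chi_n)+\mathsf e_\alpha(\chi_n). \tag{7.1}$$

Fix a real smooth $g$ and write $\mathsf t_k=\mathsf t_k(p;g)$. For $\alpha=0$, the problem is the family of strip problems over all phases [MV, AA]. Its solution is $V_1+V_\infty$, where
$$V_\infty=\sum_{k\in\Lambda\cap\mathbb Rp}\mathsf t_ke^{ik\cdot(\theta+tp)}$$
and $V_1$ decays exponentially with all its derivatives. Since $D_0V_\infty=0$,
$$D_\alpha\cdot aD_\alpha V_1=O(|\alpha|e^{-ct}). \tag{7.2}$$

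Let $X=\sum\mathsf t_ke^{ik\cdot(\theta+tn)-\omega_kt}$ be the bounded solution of $D_\alpha\cdot\bar AD_\alpha X=0$ with the same trace as $V_\infty$. With $\xi=\pi_nk$,
$$\omega_k=\big[(\bar A_{nn}\bar A_{\xi\xi}-\bar A_{n\xi}^2)^{1/2}-i\bar A_{n\xi}\big]/\bar A_{nn}.$$
Hence $|D_\alpha^jX|\le C|\alpha|^je^{-c|\alpha|t}$ for $j\ge1$, and
$$\iint\bar AD_\alpha X\cdot D_\alpha X=|\alpha|(\bar A_{pp}\bar A_{ee}-\bar A_{pe}^2)^{1/2}\sum|k||\mathsf t_k|^2+O(\alpha^2). \tag{7.3}$$

Put $Y=X-\phi(t)\chi\cdot D_\alpha X$, where $\phi(0)=0$ and $\phi=1$ for $t\ge1$. The matrix $a(I-\nabla\chi)-\bar A$ is the divergence of a skew periodic tensor. It follows that $D_\alpha\cdot aD_\alpha Y=D_\alpha\cdot R$, with
$$|R|\le C|\alpha|\mathbf 1_{t\le1}+C\alpha^2e^{-c|\alpha|t}.$$
If $Z$ vanishes at $t=0$, then $\|Z(t)\|_{L^2(\mathbb T^d)}\le t^{1/2}\|D_\alpha Z\|_{L^2}$. Together with (7.2), this gives
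$$|\mathcal Q(V_1+Y,Z)|\le C|\alpha|\,\|D_\alpha Z\|_{L^2}.$$
Since $V_1+Y$ has trace $g$, we conclude that
$$\mathsf e_\alpha(g)=\mathcal Q(V_1,V_1+2V_\infty)+2\mathcal Q(V_1,Y-V_\infty)+\mathcal Q(Y,Y)+O(\alpha^2).$$

The first term is smooth in $\alpha$. The second is $O(\alpha^2)$ by (7.2), because $Y-V_\infty$ vanishes at $t=0$ and is $O(|\alpha|(1+t))$.

The third equals (7.3) up to $O(\alpha^2)$. Indeed, $a(I-\nabla\chi)^T(I-\nabla\chi)-\bar A$ has mean zero, so it is a periodic divergence, and one integration by parts bounds its contribution by $C\alpha^2$.

Thus $\mathsf e_\alpha(g)$ is an affine function of $\alpha$ plus (7.3), up to $O(\alpha^2)$. Apply this by polarization to $\chi_n=\chi_p\cos\alpha+\chi_e\sin\alpha$, and insert the result in (7.1). This proves the formula for irrational $n$. It extends to all $n$ because $\mathsf d$ is continuous. ∎
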